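\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Orthogonal periods of cusp forms and Sali\'e sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sum of a Maass cusp form for $\GL_n(\Z)$ over a genus of positive definite quadratic forms, that is, its orthogonal period. For every genus of mass $M$ this period is shown to be $O(M^{1/2+4/n+\eps})$, which approaches square-root cancellation as $n$ grows.
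\end{abstract}
\maketitle

\section{Introduction}

The distribution of the classes in a genus of quadratic forms has been studied most closely in two variables. The positive binary forms of fundamental discriminant $-D$ give $D^{1/2+o(1)}$ points on the modular surface. Using estimates of Iwaniec \cite{Iw}, Duke \cite{Du} showed that the sum of a Maass cusp form over these points is smaller than their number by a power of $D$. One expects square-root cancellation in this sum. That would follow from the Lindel\"of hypothesis for quadratic twists, and it is not known.

Now let $n\geq 3$, let $\cG$ be a genus of positive definite quadratic forms in $n$ variables, and let $\phi$ be a Maass cusp form for $\GL_n(\Z)$. Writing $\epsilon(x)$ for the number of automorphisms of $x$, define
\begin{equation}\label{eq:def}
M(\cG)=\sum_{x\in\cG/\GL_n(\Z)}\frac1{\epsilon(x)}
\qquad\text{and}\qquad
P_\cG(\phi)=\sum_{x\in\cG/\GL_n(\Z)}\frac{\phi(x)}{\epsilon(x)}.
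\end{equation}
The first number is the mass of $\cG$. Up to normalization, the second is the period of $\phi$ over the adelic orthogonal group of $\cG$. Trivially $P_\cG(\phi)\ll M(\cG)$. These periods have been approached from two directions.
\begin{itemize}
\item Einsiedler, Margulis, Mohammadi and Venkatesh \cite[Section 3]{EMMV} use unipotent dynamics to show that genera equidistribute. They save a factor $M(\cG)^{\kappa}$ over the trivial bound, for an unspecified $\kappa>0$ depending on $n$. See Eskin--Oh \cite{EO} for earlier work on indefinite forms and \cite{ELMW} for later developments.
\item Jacquet \cite{Ja91} conjectured that orthogonal periods are governed by Whittaker coefficients on the double cover of $\GL_n$. Identities of this kind for Eisenstein series were proved by Chinta--Offen \cite{CO} on $\GL_3$ and by Chinta--Pereira J\'unior \cite{CP} on $\GL_4$. For the local theory see \cite{Of,Do,CL}. These coefficients are not in general Euler products, so one cannot appeal to bounds for $L$-functions.
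\end{itemize}

The main result of the present paper, Theorem \ref{thm:main}, is that
\begin{equation}\label{eq:intro}
P_\cG(\phi)\ll_{\phi,\eps} M(\cG)^{\frac12+\frac4n+\eps}
\end{equation}
for every genus $\cG$. There is no condition on the determinant or on the local structure of $\cG$. Thus for cusp forms any $\kappa<\frac12-\frac4n$ is admissible. The bound is nontrivial for $n\geq9$. We also prove the following.
\begin{itemize}
\item An integral genus of determinant $D$ has $P_\cG(\phi)\ll D^{\frac{n-1}4+1+\eps}$ (Corollary \ref{cor:det}). For squarefree $D$ the mass is $D^{\frac{n-1}2+o(1)}$, so this is nontrivial for $n\geq 6$.
\item If $\phi$ is a Hecke eigenform with a nonzero period, no exponent below $\frac12$ is possible in \eqref{eq:intro}. An exponent $\frac12+\frac cn$ with $c<\frac12$ would already go beyond the bound of Luo--Rudnick--Sarnak \cite{LRS} towards the Ramanujan conjecture for such $\phi$ when $n$ is large (Proposition \ref{prop:opt}).
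\item The Dirichlet series of \cite{CP} counts planes in $\Z^4$. Its analogue in dimension $N$, twisted by two cusp forms, has coefficients $O(D^{N/4+3/2+\eps})$ in place of the trivial $O(D^{N/2-1+\eps})$ (Theorem \ref{thm:sub}).
\end{itemize}

The proof uses neither dynamics nor the metaplectic group. The Fourier expansion of $\phi$ turns $P_\cG(\phi)$ into a sum of exponential sums indexed by the principal minors $d_1,\dots,d_{n-1}$ of a symmetric matrix. In the simplest case, when the $d_k$ are distinct odd primes and we sum over all integral forms of determinant $d_n$, these are products of Sali\'e sums
\[
\prod_{k=1}^{n-1}S(d_{k-1}d_{k+1};d_k),\qquad S(t;d)=\sum_{b^2\equiv -t\ (d)}e(b/d),\qquad d_0=1.
\]
The matrix $(S(st;d))_{s,t\in(\Z/d)^\times}$ has norm at most $\sqrt d$. Hence the sum over the $d_k$ is a matrix coefficient of a product of operators, each of which saves a square root, and we lose only at the two ends. For general $d_k$ we replace this matrix by the Fourier transform on a discriminant group. Bilinear estimates of this type for a single Kloosterman sum are classical; for $\GL_3$ see Young \cite{Yo} and Blomer--Buttcane \cite{BB}. Inductive Fourier arguments for Kloosterman integrals go back to Jacquet \cite{Ja03} and Offen \cite{Of}, who use them to prove local identities.

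The paper is arranged as follows. Section \ref{sec:genus} recalls the size of the mass. Section \ref{sec:cusp} passes from periods to Kloosterman integrals. In Section \ref{sec:local} we express forms with denominators through integral forms in more variables, which allows us to treat every genus. Section \ref{sec:sums} contains the main estimate, and Section \ref{sec:main} proves \eqref{eq:intro} and discusses its sharpness. Section \ref{sec:sub} gives the application to sublattices, and Section \ref{sec:further} collects some open problems.

\section{Genus classes and their masses}
\label{sec:genus}

We fix $n\geq3$. Implied constants may depend on $n$, $\eps$ and $\phi$, but not on the genus or on a prime $p$. An exponent $O(1)$ depends on $n$ alone. We write $x[g]={}^tgxg$ and $e(t)=e^{2\pi it}$. Additive Haar measures over $\Q_p$ give the integral points volume $1$, and compact groups carry their probability measures. For a submersion $f$, we write $\delta(f(y)-t)\,dy$ for the Leray measure on the fibre $f=t$. For a partition $\alpha=(\alpha_1\geq\alpha_2\geq\cdots)$ put
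\[
|\alpha|=\sum_i\alpha_i,\qquad \nu(\alpha)=\sum_i(i-1)\alpha_i .
\]

By an \emph{orbit} we mean a $\GL_k(\Z_p)$-orbit $\cO$ of nonsingular matrices in $\Sym_k(\Q_p)$, with $k\leq 2n$. Let $p^{\lambda_1},\dots,p^{\lambda_k}$ be its elementary divisors, $\lambda_1\leq\dots\leq\lambda_k$. The absolute values of the negative $\lambda_i$ form a partition $\alpha=\alpha(\cO)$, and the positive $\lambda_i$ form a partition $\beta=\beta(\cO)$. When $\cO$ is integral we call $\beta$ its \emph{type}. The volume of $\cO$ is inversely proportional to its local density of automorphisms. The formulas for that density in \cite[Section 5.6]{Ki} or \cite{CS} give, for all $p$,
\begin{equation}\label{eq:vol}
\vol(\cO)\asymp p^{-\sum_i(k+1-i)\lambda_i}=p^{k|\alpha|-\nu(\alpha)-|\beta|-\nu(\beta)}.
\end{equation}
The determinant is uniformly distributed on a coset of $\Z_p^{\times2}$, and each of its fibres in $\cO$ consists of one or two $\SL_k(\Z_p)$-orbits of equal measure. So if $\cO$ is integral of type $\beta$, each $\SL_k(\Z_p)$-orbit $Z\subset\cO$, of determinant $t$, satisfies
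\begin{equation}\label{eq:leray}
\int_Z\delta(\det y-t)\,dy\asymp p^{-\nu(\beta)}.
\end{equation}
For $k=n$ we put
\begin{equation}\label{eq:mu}
\mu(\cO)=\prod_{i<j}p^{(\lambda_j-\lambda_i)/2}
=p^{\frac{n-1}2(|\alpha|+|\beta|)-\nu(\alpha)-\nu(\beta)}.
\end{equation}
By \eqref{eq:vol}, $\mu(\cO)\asymp|\det\cO|_p^{-(n+1)/2}\vol(\cO)$.

A \emph{genus} $\cG$ is the set of positive definite matrices in $\Sym_n(\Q)$ which lie, for every $p$, in the same orbit $\cG_p$ as a given one. We do not assume that $\cG$ is integral. Put $\mu(\cG)=\prod_p\mu(\cG_p)$. The Minkowski--Siegel mass formula \cite{CS} shows that
\begin{equation}\label{eq:mass}
C^{-\omega-1}\leq M(\cG)/\mu(\cG)\leq C^{\omega+1},
\end{equation}
where $C=C(n)$ and $\omega$ is the number of primes with $\mu(\cG_p)>1$. Finally define
\[
\Delta=\prod_pp^{|\alpha(\cG_p)|},\quad D=\prod_pp^{|\beta(\cG_p)|},\quad
H=\max(D,\Delta),\quad T=(D/\Delta)^{1/n}.
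\]
Every $x\in\cG$ has determinant $T^n$, and all its minors lie in $\Delta^{-1}\Z$. Multiplying $\cG$ by a positive rational number changes $H$, but not $M(\cG)$, $\mu(\cG)$ or $P_\cG(\phi)$.

\begin{lem}\label{lem:scale}
Every genus can be rescaled so that $H\leq\mu(\cG)^{4/n}$.
\end{lem}

\begin{proof}
Rescale so that $\lambda_{\lceil n/2\rceil}=0$ at every $p$, and put $g_k=\lambda_{k+1}-\lambda_k$. Then
\[
|\alpha|+|\beta|=\sum_kg_k\min(k,n-k)\leq\frac2n\sum_kg_kk(n-k)=\frac4n\log_p\mu(\cG_p).\qedhere
\]
\end{proof}

\section{Cusp forms and Kloosterman integrals}
\label{sec:cusp}

In this section we reduce the period to a sum of local integrals. We regard $\phi$ as a function on positive definite real matrices, invariant under scaling and under $x\mapsto x[\gamma]$ for $\gamma\in\GL_n(\Z)$.

Let $N$ be the group of upper triangular unipotent matrices. A symmetric matrix $x$ with nonzero leading principal minors $d_1,\dots,d_n$ is uniquely of the form $a[u]$, with $u\in N$ and $a=\diag(a_k)$. Here $a_k=d_k/d_{k-1}$ and $d_0=1$. For $h\in\Z^{n-1}$ put $h\cdot u=\sum_kh_ku_{k,k+1}$. Let $\psi_p$ be the restriction of $e(\cdot)$ to $\Q_p/\Z_p\subset\Q/\Z$. The Kloosterman integral of a function $F$ on $\Sym_n(\Q_p)$ is
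\begin{equation}\label{eq:K}
\begin{split}
K_p(F;h,d)&=\int_{N(\Q_p)}F(a[u])\psi_p(h\cdot u)\,du\\
&=\int F(x)\psi_p(h\cdot u(x))\prod_{k=1}^n\delta(d_k(x)-d_k)\,dx .
\end{split}
\end{equation}
The two integrals agree because $x\mapsto(d,u)$ has Jacobian $1$.

For $Y\geq2$, by \emph{data of size $Y$} we mean integers $1\leq h_k\leq Y$ and functions $w_k$, for $1\le k<n$, such that $|w_k|\leq1$ and $w_k$ is supported in $[T^k/Y,T^kY]$. For a family $F=(F_p)$ put
\begin{equation}\label{eq:Sigma}
\Sigma(F)=\sum_{d_1,\dots,d_{n-1}\in\Q}\ \prod_{k=1}^{n-1}w_k(d_k)\prod_pK_p(F_p;h,d),\qquad d_n=T^n.
\end{equation}
We write $\one_\cG$ for the family $(\one_{\cG_p})$.

\begin{prop}\label{prop:red}
Let $L=2H^\eps$. Then $P_\cG(\phi)\ll L^{O(1)}(1+\sup|\Sigma(\one_\cG)|)$, where the supremum is over data of size $Y=L^{O(1)}$.
\end{prop}

\begin{proof}
For $x\in\cG$, Poisson summation gives
\[
\sum_{\xi\in\Z^n\smallsetminus0}e^{-\pi Tx^{-1}[\xi]/L}
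=L^{n/2}-1+L^{n/2}\sum_{\eta\in\Z^n\smallsetminus 0}e^{-\pi Lx[\eta]/T}.
\]
If $\ell$ is the minimum of $x/T$, the last sum is $O_A((L\ell)^{-A})$ for $A\geq n/2$, while $\phi(x)\ll_A\ell^A$ by rapid decay. Multiply by $\phi(x)/\epsilon(x)$ and sum over the classes. Since $M(\cG)\ll H^{O(1)}$, the right side becomes $(L^{n/2}-1)P_\cG(\phi)+O(1)$.

On the left we write $\xi$ as a multiple of a primitive vector and insert the Fourier expansion of Piatetski-Shapiro and Shalika \cite[Section 5.3]{Go},
\[
\phi(x)=\sum_{\gamma\in\GL_{n-1}(\Z)/N_{n-1}(\Z)}\ \sum_{h_1,\dots,h_{n-1}\geq1}W_h(x[\diag(\gamma,1)]),
\]
where $W_h(x)=\int_{N(\R)/N(\Z)}\phi(x[v])e(-h\cdot v)\,dv$. Note that $W_h(a[u])=W_h(a)e(h\cdot u)$. Unfolding gives
\begin{equation}\label{eq:unfold}
(L^{n/2}-1)P_\cG(\phi)=\sum_h\sum_{a[u]\in\cG/N(\Z)}W_h(a)\,\vartheta\Big(\frac T{La_n}\Big)e(h\cdot u)+O(1),
\end{equation}
with $\vartheta(t)=\sum_{l\geq1}e^{-\pi l^2t}\ll_At^{-1/2}(1+t)^{-A}$. All derivatives of $\phi$ on the group are bounded, so integration by parts gives
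\[
W_h(a)\ll_A\prod_k(1+h_k^2a_{k+1}/a_k)^{-A}.
\]
The same bounds hold for derivatives with respect to $\log t$ and $\log a_k$.

Let $R$ be the maximum of $1$, $T/(La_n)$ and the numbers $h_k^2a_{k+1}/a_k$. Then $a_k/T\geq L^{-1}R^{-n}$ for all $k$. As $\prod a_k=T^n$, all of $(a_k/T)^{\pm1}$ and $h_k$ are at most $(LR)^{O(1)}$. The matrices in $\Delta\cG$ are integral, and the number of $N(\Z)$-classes of integral matrices with given minors is at most the product of those minors. Hence \eqref{eq:unfold} has at most $(HLR_0)^{O(1)}$ terms with $R\leq R_0$, and each term is $O_A(L^{O(1)}R^{-A})$. So the sum converges absolutely, and the terms with $R>L$ contribute $O(1)$ in absolute value.

We may therefore restrict to $h_k\leq Y$ and to the box $T^k/Y\leq d_k\leq T^kY$, with $Y=L^{O(1)}$. Multiply $W_h\vartheta$ by a smooth cutoff equal to $1$ on this box, and apply Fourier inversion in the variables $\log d_k$. On the box, this writes $W_h\vartheta$ as an integral of products $\prod d_k^{it_k}$ against a function of $L^1$-norm $\ll L^{O(1)}$. Finally, strong approximation for $N$ shows that the sum of $e(h\cdot u)$ over the $a[u]\in\cG/N(\Z)$ with given $a$ is $\prod_pK_p(\one_{\cG_p};h,d)$.
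\end{proof}

\section{Denominators and Schur complements}
\label{sec:local}

The argument of the next section needs integral matrices, whereas Lemma \ref{lem:scale} introduces denominators. We remove them by adding variables. For an integral genus this section may be skipped, taking $r=0$ and $\Psi_\cO=\one_\cO$ throughout.

\subsection{The functions $\Psi_\cO$}
Let $\cO\subset\Sym_n(\Q_p)$ be an orbit, and let $r$ be the number of parts of $\alpha=\alpha(\cO)$. By the Jordan decomposition, $\cO$ contains a matrix $x^\circ=(-z^{-1})\perp x_+$, where $z\in p\Sym_r(\Z_p)$ has type $\alpha$ and $x_+$ is integral of type $\beta=\beta(\cO)$. We consider the matrices
\begin{equation}\label{eq:y}
y=\begin{pmatrix}z&b\\{}^tb&c\end{pmatrix}\in\Sym_{r+n}(\Z_p),
\qquad\text{with Schur complement}\quad x=c-z^{-1}[b].
\end{equation}
One of them is $y^\circ=\left(\begin{smallmatrix}z&1_r\\1_r&0\end{smallmatrix}\right)\perp x_+$, which has type $\beta$ and Schur complement $x^\circ$.

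Fix a number $B\geq1$. Call $\cO$ \emph{exceptional} if $r\geq1$ and either $p=2$ or $|\alpha|+|\beta|>B$. In that case let $\Gamma$ be the group of $g\in\GL_{r+n}(\Z_p)$ with $g\equiv\diag(1_r,*)\pmod{p^2}$. Otherwise let $\Gamma=\GL_{r+n}(\Z_p)$. Let $\Phi$ be the characteristic function of $y^\circ[\Gamma]$, and define
\begin{equation}\label{eq:Psi}
\Psi_\cO(x)=p^{n|\alpha|-\nu(\alpha)}\int\Phi\begin{pmatrix}z&b\\{}^tb&x+z^{-1}[b]\end{pmatrix}db .
\end{equation}
This function is $\GL_n(\Z_p)$-invariant, and it equals $\one_\cO$ if $r=0$. Choose $b$ and $c$ in \eqref{eq:y} at random, and let $\pi(\cO')$ be the probability that $\Phi(y)=1$ and $x\in\cO'$. The value of $\Psi_\cO$ on an orbit $\cO'$ is then
\begin{equation}\label{eq:value}
\Psi_\cO(\cO')=p^{n|\alpha|-\nu(\alpha)}\pi(\cO')/\vol(\cO').
\end{equation}

\begin{prop}\label{prop:exc}
If $\cO$ is exceptional, then $\one_\cO=\kappa\Psi_\cO$ with $0<\kappa\ll p^{O(1)}$.
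\end{prop}

\begin{proof}
Suppose that $y=y^\circ[g]$, with $g\in\Gamma$, has upper left block $z$. Let $F$ and $F_0$ be the first $r$ columns of $g$ and of the identity. Put
\[
U=\tfrac12y^\circ(F+F_0),\qquad V=\tfrac12(F-F_0).
\]
Then $U$ has rank $r$ modulo $p$, we have $V\equiv0\pmod p$, and ${}^tUV$ is skew-symmetric because $y^\circ[F]=y^\circ[F_0]$. Extending the columns of $U$ to a basis, we find a skew-symmetric $s\equiv0\pmod p$ with $sU=V$. The Cayley transform $g_1=(1-sy^\circ)^{-1}(1+sy^\circ)$ is an integral isometry of $y^\circ$ with $g_1F_0=F$. Thus $y=y^\circ[g_1^{-1}g]$ with $g_1^{-1}g=\left(\begin{smallmatrix}1&*\\0&g_2\end{smallmatrix}\right)$, and the Schur complement of $y$ is $x^\circ[g_2]$. So $\Psi_\cO$ is supported on $\cO$.

Now suppose that the first $2r$ rows of $y$ agree with those of $y^\circ$ modulo $p^4$, and that the Schur complement of its upper left $2r\times2r$ block is $x_+[g_3]$ with $g_3\equiv1\pmod{p^2}$. That block is unimodular. Splitting it off and applying Hensel's lemma to it gives $\Phi(y)=1$. By \eqref{eq:vol} applied to $x_+$, we get $\pi(\cO)\gg p^{-|\beta|-\nu(\beta)-O(1)}$. Hence $\Psi_\cO(\cO)\gg p^{-O(1)}$ by \eqref{eq:value} and \eqref{eq:vol}.
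\end{proof}

\subsection{Adding one variable}
For the remaining orbits we cannot afford a factor $p^{O(1)}$. This is why we took $\Gamma=\GL_{r+n}(\Z_p)$, but then $\Psi_\cO$ may be nonzero on other orbits. The next lemma will control these values.

\begin{lem}\label{lem:border}
Let $p$ be odd and let $m\in\Sym_k(\Z_p)$ have type $\sigma$. For random $v\in\Z_p^k$ and $c\in\Z_p$, the probability that $\left(\begin{smallmatrix}m&v\\{}^tv&c\end{smallmatrix}\right)$ has type $\tau$ is
\[
\ll p^{-(\nu(\tau)-\nu(\sigma)+|\tau|)/2}\min\big(1,p^{-(|\tau|-|\sigma|)/2}\big).
\]
\end{lem}

\begin{proof}
We may assume $m=\diag(p^{\sigma_i}/u_i)$ with units $u_i$, and we put $\sigma_{k+1}=0$. Define $f_k=c$ and
\[
f_l=p^{\sigma_{l+1}-\sigma_{l+2}}f_{l+1}-u_{l+1}v_{l+1}^2\qquad(0\leq l<k).
\]
Deleting the first $l$ rows and columns of the bordered matrix leaves a minor of valuation $\val f_l+\sum_{i\geq l+2}\sigma_i$. If the type is $\tau$, this is at least $\sum_{i>l}\tau_i$. So $\val f_l\geq j_l$ for all $l$, where $j_l=\sum_{i>l}\tau_i-\sum_{i\geq l+2}\sigma_i$. We have
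\[
\sum_{l=0}^kj_l=\nu(\tau)-\nu(\sigma)+|\tau|,\qquad j_0-\sigma_1=|\tau|-|\sigma|.
\]
For $t\in\Z_p$, a unit $u$ and any integer $j$,
\begin{equation}\label{eq:ball}
\vol\{v\in\Z_p:\val(t-uv^2)\geq j\}\leq2\min\big(p^{-j/2},\,p^{-j}|t|_p^{-1/2}\big).
\end{equation}
Integrate over $v_1,v_2,\dots,v_k,c$ in this order. The first bound in \eqref{eq:ball} shows that the probability is $\ll p^{-\sum j_l/2}$.

With the second bound, the integral over $v_1$ is $\ll p^{-j_0+(\sigma_1-\sigma_2)/2}|f_1|_p^{-1/2}$. Summing over the possible valuations of $f_l$, we also get
\[
\int_{\val f_l\geq j_l}|f_l|_p^{-1/2}\,dv_{l+1}\ll p^{-j_l/2+(\sigma_{l+1}-\sigma_{l+2})/2}|f_{l+1}|_p^{-1/2},
\]
and the last integral, over $c$, is $\ll p^{-j_k/2}$. So the probability is also $\ll p^{-\sum j_l/2-(j_0-\sigma_1)/2}$.
\end{proof}

\subsection{Inversion}

\begin{prop}\label{prop:inv}
If $\cO$ is not exceptional, then $\one_\cO=\sum\kappa(\cO')\Psi_{\cO'}$ with $O_B(1)$ terms. The orbits $\cO'$ are not exceptional, their determinants have the same valuation as that of $\cO$, and $|\alpha(\cO')|\leq|\alpha(\cO)|$. Moreover
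\[
\kappa(\cO')\ll_Bp^{(|\alpha(\cO)|-|\alpha(\cO')|)/2}\big(\mu(\cO)/\mu(\cO')\big)^{1/2}.
\]
\end{prop}

\begin{proof}
We may assume $r\geq1$, so that $p$ is odd and $|\alpha|+|\beta|\leq B$. Let $y$ be as in \eqref{eq:y} with $\Phi(y)=1$, let $\cO'$ be the orbit of $x$, and mark its invariants by primes. Since $\det y=\det z\det x$, we have $|\beta'|-|\alpha'|=|\beta|-|\alpha|$.

\emph{The support.} The image of $x:\Z_p^n\to(\Q_p/\Z_p)^n$ has order $p^{|\alpha'|}$, and this map factors through $b:\Z_p^n\to\Z_p^r/z\Z_p^r$. So $|\alpha'|\leq|\alpha|$, with strict inequality unless $b$ has rank $r$ modulo $p$.

Suppose $b$ has rank $r$ modulo $p$. After a change of basis $b=(1_r\ 0)$. Let $c_1$ be the upper left $r\times r$ block of $c$. Then
\[
y\simeq\begin{pmatrix}z&1_r\\1_r&c_1\end{pmatrix}\perp x_1,\qquad x\simeq(c_1-z^{-1})\perp x_1
\]
with the same integral matrix $x_1$. The first summand of $y$ is unimodular with determinant $\equiv(-1)^r\pmod p$, so its class does not depend on $c_1$. By the cancellation law over $\Z_p$, we have $\Phi(y)=1$ if and only if $x_1\simeq x_+$. Also $c_1-z^{-1}=(-z^{-1})[(1-zc_1)^{1/2}]$, where the binomial series converges because $p\mid z$. So $\cO'=\cO$ in this case.

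\emph{The value on $\cO$.} A random $b$ has rank $r$ modulo $p$ with probability $\gg1$, and then $x_1$ is uniformly distributed in $\Sym_{n-r}(\Z_p)$. Hence $\pi(\cO)\gg p^{-|\beta|-\nu(\beta)}$, and $\Psi_\cO(\cO)\gg1$ by \eqref{eq:value} and \eqref{eq:vol}.

\emph{The upper bound.} Conditionally on $\Phi(y)=1$ and $x\in\cO'$, the matrix $x$ is distributed as $x'[g]$ for random $g\in\GL_n(\Z_p)$, where $x'\in\cO'$ is diagonal with increasing valuations. The polynomials $p^{-\lambda'_1-\dots-\lambda'_k}d_k(x'[g])$ have integral coefficients and bounded degree, and they are units at $g=1$. So they are all units with probability $\gg1$. In that event the upper left block of $y$ of size $r+k$ has determinant of valuation
\[
e_k=|\alpha|+\lambda'_1+\dots+\lambda'_k\qquad(0\leq k\leq n).
\]
This leaves $O_B(1)$ possible sequences of types for these blocks, each beginning with $\alpha$ and ending with $\beta$. Let $r'$ be the number of parts of $\alpha'$, so that $e_{r'}=|\alpha|-|\alpha'|$. Apply Lemma \ref{lem:border} to each of the $n$ steps, using the first entry of the minimum for the first $r'$ steps and the second entry afterwards. We obtain
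\[
\pi(\cO')^2\ll_Bp^{-\nu(\beta)+\nu(\alpha)-(e_1+\dots+e_n)-(e_n-e_{r'})}.
\]
Here $e_n=|\beta|$, and $p^{-(e_1+\dots+e_n)}\asymp p^{-n|\alpha|}\vol(\cO')$ by \eqref{eq:vol}. Therefore \eqref{eq:value} gives
\[
\Psi_\cO(\cO')^2\ll_Bp^{|\alpha|-|\alpha'|}\,\frac{\vol(\cO)}{\vol(\cO')}\asymp\frac{q(\cO)^2}{q(\cO')^2},
\qquad q(\cO):=\big(p^{|\alpha|}\mu(\cO)\big)^{1/2}.
\]

Now consider the $O_B(1)$ orbits with $|\alpha|+|\beta|\leq B$ and the given value of $|\beta|-|\alpha|$, ordered by $|\alpha|$. We have shown that the matrix $\big(\Psi_\cO(\cO')q(\cO')/q(\cO)\big)$ is triangular, with entries $O_B(1)$ and diagonal entries $\gg1$. Its inverse is triangular with entries $O_B(1)$, which is the assertion.
\end{proof}

\section{Sums of Kloosterman integrals}
\label{sec:sums}

Fix a genus $\cG$ and data of size $Y$. For $p\nmid\Delta$ let $\cO_p=\cG_p$. For $p\mid\Delta$ let $\cO_p$ be one of the orbits in the expansion of $\one_{\cG_p}$ given by Proposition \ref{prop:exc} or \ref{prop:inv}. The objects attached to $\cO_p$ in Section \ref{sec:local} receive a subscript $p$. Put
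\[
\Delta'=\prod_pp^{|\alpha_p|},\qquad D'=\prod_pp^{|\beta_p|}=\Delta'T^n,
\]
and let $E$ be the product of the primes at which $\cO_p$ is exceptional.

\begin{thm}\label{thm:sum}
For $\Psi=(\Psi_{\cO_p})$ we have
\[
\Sigma(\Psi)\ll H^\eps(EY)^{O(1)}\max(D',\Delta')\prod_p\mu(\cO_p)^{1/2}.
\]
\end{thm}

We begin with a bound for a local density. Write $m^\sharp=\det(m)\,m^{-1}$.

\begin{lem}\label{lem:dens}
Let $k\geq2$, let $m\in\Sym_k(\Z_p)$ be nonsingular, and let $0\neq t\in\Z_p$ and $\xi_0\in\Z_p^k$. The integral of $\delta(m^\sharp[\xi]-t)\,d\xi$ over the primitive $\xi\in\xi_0+m\Z_p^k$ is at most $8$. It is at most $1+1/p$ if $p\nmid2t\det m$.
\end{lem}

\begin{proof}
Put $\xi=\xi_0+m\eta$. Then $m^\sharp[\xi]=m^\sharp[\xi_0]+\det(m)f(\eta)$, where $f(\eta)=2\,{}^t\xi_0\eta+m[\eta]$ has gradient $2\xi$. The two factors $|\det m|_p$ cancel, so the integral is that of $\delta(f(\eta)-t')\,d\eta$, for some $t'$, over the $\eta$ with $\xi$ primitive.

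Let $p$ be odd. By Hensel's lemma the integral is $p^{1-k}$ times the number of nonsingular solutions of $f=t'$ modulo $p$. This is at most $2$, since $f$ has degree at most $2$. If $p\nmid t\det m$, the usual point count on a nondegenerate quadric gives at most $1+1/p$. If $p=2$, then on each coset of $4\Z_2^k$ where $\xi$ is primitive, $f$ is uniformly distributed on a coset of $8\Z_2$. This gives the bound $8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
\emph{Step 1: notation.} Only $d_k\in\Delta'^{-1}\Z$ contribute to \eqref{eq:Sigma}. For $0<k<n$ let $I_k$ be the set of such numbers in $[T^k/Y,T^kY]$. Put $I_0=\{1\}$, $w_0=1$ and $I_n=\{T^n\}$. For $d\in I_k$ the integer $\Delta'd$ is at most $HY$. So the factors of \eqref{eq:Sigma} with $p>HY$ equal $1$, and from now on all products are over $p\leq HY$. Put
\[
\mathfrak o=\prod\Z_p,\qquad \Lambda_k=\prod\Z_p^{r_p+k},\qquad S_k=\prod\Sym_{r_p+k}(\Z_p),
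\]
and let $\psi=\prod\psi_p$, $\Phi=\prod\Phi_p$ and $\zeta=(\det z_p)_p$, where an empty determinant is $1$. Let $\Gamma_k$ be the group of $g\in\prod\SL_{r_p+k}(\Z_p)$ such that each $\diag(g_p,1)$ lies in the group $\Gamma$ attached to $\cO_p$. Thus $\Gamma_0\subset\dots\subset\Gamma_n$, and $\Phi$ is $\Gamma_n$-invariant.

For $y\in S_k$ and $j\leq k$, let $y_j\in S_j$ be its upper left block. We give
\[
S_k(d)=\{y\in S_k:\det y=\zeta d\},\qquad
S_k(d',d)=\{y\in S_k(d):\det y_{k-1}=\zeta d'\}
\]
their Leray measures. A delta function attached to an empty determinant is to be omitted. For $m\in S_k(d)$, the discriminant group $A(m)=\Lambda_k/m\Lambda_k$ has order $\Delta'd$. It carries the perfect pairing $\psi({}^t\xi m^{-1}v)$, and $m^{-1}[v]$ is well defined on it modulo $\mathfrak o$.

Write $y\in S_{k+1}$ as $\left(\begin{smallmatrix}m&v\\{}^tv&c\end{smallmatrix}\right)$. For $k\geq1$ let $\mathbf e$ be the last basis vector of $\Lambda_k$, and put $\theta_k(y)=\psi(h_k\,{}^t\mathbf e\,m^{-1}v)$. The number ${}^t\mathbf e\,m^{-1}v$ is the coordinate $u_{k,k+1}$ of the Schur complement of $y_0$ in $y$.

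Insert \eqref{eq:Psi} into \eqref{eq:K}. Rescaling the $n$ delta functions by $\zeta$ cancels the factors $p^{n|\alpha_p|}$. The resulting integral does not change when $z=(z_p)$ is moved within its $\Gamma_0$-orbit $Z\subset S_0(1)$, so we may average over $Z$. This gives $\Sigma(\Psi)=\vol(Z)^{-1}\prod p^{-\nu(\alpha_p)}\cdot J$, where
\[
J=\sum_{d_k\in I_k}\prod_{k<n}w_k(d_k)\int_{S_n}\one_Z(y_0)\Phi(y)\prod_{k=1}^{n-1}\theta_k(y_{k+1})\prod_{k=0}^n\delta(\det y_k-\zeta d_k)\,dy .
\]
By \eqref{eq:leray},
\begin{equation}\label{eq:ends}
\begin{gathered}
\Sigma(\Psi)\ll H^\eps E^{O(1)}|J|,\qquad \vol(Z)\ll H^\eps\prod p^{-\nu(\alpha_p)},\\
\int_{S_n(T^n)}\Phi\ll(HY)^\eps\prod p^{-\nu(\beta_p)}.
\end{gathered}
\end{equation}
In the last bound each prime $p\nmid 2D\Delta$ contributes at most $1+O(1/p)$, as one sees by counting matrices modulo $p$.

\emph{Step 2: two integration formulas.} Suppose $f(y)$ depends only on $m$ and on the class of $v$ in $A(m)$. Since $\det y=\det(m)(c-m^{-1}[v])$, integration over $c$ gives
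\begin{equation}\label{eq:up}
\int_{S_{k+1}(d,d'')}f=\int_{S_k(d)}\ \sum_{\substack{v\in A(m)\\ m^{-1}[v]+d''/d\,\in\,\mathfrak o}}f(m,v).
\end{equation}
Next let $k\ge1$, and put $\xi_g={}^tg^{-1}\mathbf e$ for $g\in\Gamma_k$. Then $\det(m[g]_{k-1})=m^\sharp[\xi_g]$. The measure on $S_k(d)$ is $\Gamma_k$-invariant, so every locally constant $f$ satisfies
\begin{equation}\label{eq:down}
\int_{S_k(d',d)}f=\int_{S_k(d)}\int_{\Gamma_k}f(m[g])\,\delta(m^\sharp[\xi_g]-\zeta d')\,dg .
\end{equation}
For $d'\in I_{k-1}$, $d\in I_k$, $m\in S_k(d)$ and $\xi\in A(m)$ we claim that
\begin{equation}\label{eq:rho}
\int_{\xi_g\equiv\xi}\delta(m^\sharp[\xi_g]-\zeta d')\,dg\leq\rho,\qquad\text{where }\rho\ll(HY)^\eps E^{O(1)}.
\end{equation}
Indeed, the factor at $p$ is at most $1$ if $r_p+k=1$. Otherwise the $p$-component of $\xi_g$ is uniformly distributed on an open set of primitive vectors. This set has volume at least $1-p^{-2}$ if $p\nmid E$, and at least $p^{-4n}$ if $p\mid E$. So \eqref{eq:rho} follows from Lemma \ref{lem:dens} and the divisor bound.

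\emph{Step 3: the recursion.} We define functions $V_k$ on the spaces $S_k(d',d)$, for $d'\in I_{k-1}$ and $d\in I_k$. Start with $V_1(y)=\one_Z(y_0)$. Given $V_k$, put, for $m\in S_k(d)$ and $\xi\in A(m)$,
\begin{align}
U_k(m,\xi)&=\sum_{d'\in I_{k-1}}w_{k-1}(d')\int_{\xi_g\equiv\xi}V_k(m[g])\,\delta(m^\sharp[\xi_g]-\zeta d')\,dg,\label{eq:U}\\
V_{k+1}(y)&=\sum_{\xi\in A(m)}U_k(m,\xi)\,\psi(h_k\,{}^t\xi m^{-1}v)\qquad(k<n).\label{eq:V}
\end{align}
We claim that for every locally constant $\Gamma_{k-1}$-invariant $F$ on $S_k(d_k)$,
\begin{multline}\label{eq:claim}
\sum_{d_0,\dots,d_{k-2}}\ \prod_{j\leq k-2}w_j(d_j)\int_{S_k}\one_Z(y_0)F(y)\prod_{j=1}^{k-1}\theta_j(y_{j+1})\prod_{j=0}^k\delta(\det y_j-\zeta d_j)\,dy\\
=\int_{S_k(d_{k-1},d_k)}V_kF .
\end{multline}
This is clear for $k=1$. Assume it for $k$, let $F$ be a $\Gamma_k$-invariant function on $S_{k+1}(d_{k+1})$, and put
\[
F^\flat(m)=\int F(y)\theta_k(y)\,\delta(\det y-\zeta d_{k+1})\,dv\,dc .
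\]
For $g\in\Gamma_k$, the substitution $v\mapsto{}^tgv$ gives
\[
F^\flat(m[g])=\int F(y)\,\psi(h_k\,{}^t\xi_gm^{-1}v)\,\delta(\det y-\zeta d_{k+1})\,dv\,dc .
\]
In particular $F^\flat$ is $\Gamma_{k-1}$-invariant. Apply \eqref{eq:claim} to $F^\flat$, sum over $d_{k-1}$ with weight $w_{k-1}$, and use \eqref{eq:down}. By the last formula the result is \eqref{eq:claim} for $k+1$.

Taking $k=n$ and $F=\Phi$, and using \eqref{eq:down} once more, we find
\begin{equation}\label{eq:J}
J=\int_{S_n(T^n)}\Phi(m)\sum_{\xi\in A(m)}U_n(m,\xi).
\end{equation}

\emph{Step 4: the norms.} Define
\[
\|V_k\|^2=\sum_{d'\in I_{k-1}}\sum_{d\in I_k}\int_{S_k(d',d)}|V_k|^2,\qquad
\|U_k\|^2=\sum_{d\in I_k}\int_{S_k(d)}\sum_{\xi\in A(m)}|U_k(m,\xi)|^2 .
\]
A term of \eqref{eq:U} vanishes unless $d'/d\equiv m^{-1}[\xi]$ modulo $\mathfrak o$. The denominator of $d'/d$ divides $\Delta'd\le HY$, so this condition determines $d'/d$ modulo $\Z$. At most $1+Y^2/T$ values of $d'$ therefore contribute. By the Cauchy--Schwarz inequality, \eqref{eq:rho} and \eqref{eq:down},
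\begin{equation}\label{eq:n1}
\|U_k\|^2\leq\rho\,(1+Y^2/T)\,\|V_k\|^2 .
\end{equation}
In the same way, a given $v$ occurs in \eqref{eq:up} for at most $1+Y^2T$ values $d''\in I_{k+1}$. Multiplication by $h_k$ on $A(m)$ has a kernel of order at most $h_k^{2n}$. So \eqref{eq:V} and Parseval's identity on $A(m)$ give
\begin{equation}\label{eq:n2}
\|V_{k+1}\|^2\leq Y^{2n+1}\Delta'T^k\,(1+Y^2T)\,\|U_k\|^2 .
\end{equation}
At the two ends, \eqref{eq:up} and \eqref{eq:J} give
\[
\|V_1\|^2\leq\Delta'(1+Y^2T)\vol(Z),\qquad |J|^2\leq\Delta'T^n\,\|U_n\|^2\int_{S_n(T^n)}\Phi .
\]
We multiply these inequalities together with \eqref{eq:n1} and \eqref{eq:n2}. Since
\[
(1+T)^n(1+1/T)^n\prod_{k=0}^n\Delta'T^k\asymp(\Delta'D')^{\frac{n-1}2}\max(D',\Delta')^2,
\]
we obtain
\[
|J|^2\ll\rho^nY^{O(1)}\max(D',\Delta')^2\,(\Delta'D')^{\frac{n-1}2}\vol(Z)\int_{S_n(T^n)}\Phi .
\]
The theorem now follows from \eqref{eq:ends} and \eqref{eq:mu}.
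\end{proof}

\section{Bounds for orthogonal periods}
\label{sec:main}

We can now prove our main result.

\begin{thm}\label{thm:main}
Let $n\geq3$ and let $\phi$ be a Maass cusp form for $\GL_n(\Z)$. Every genus $\cG$ of positive definite rational quadratic forms in $n$ variables satisfies
\[
P_\cG(\phi)\ll_{\phi,\eps}M(\cG)^{1/2}\max(D,\Delta)^{1+\eps}
\qquad\text{and}\qquad
P_\cG(\phi)\ll_{\phi,\eps}M(\cG)^{\frac12+\frac4n+\eps}.
\]
\end{thm}

\begin{proof}
Let $0<\eps<1$. By Proposition \ref{prop:red} it is enough to bound $\Sigma(\one_\cG)$ for data of size $Y\ll H^{O(\eps)}$. Take $B=1/\eps$, so that $E\leq2(D\Delta)^{\eps}$. Expand $\one_{\cG_p}$ for each $p\mid\Delta$ by Propositions \ref{prop:exc} and \ref{prop:inv}. This writes $\Sigma(\one_\cG)$ as a combination of $O(H^\eps)$ sums $\Sigma(\Psi)$, with coefficients
\[
\ll H^{O(\eps)}(\Delta/\Delta')^{1/2}\,\mu(\cG)^{1/2}\prod_p\mu(\cO_p)^{-1/2}.
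\]
We have $\Delta'\leq\Delta$ and $\max(D',\Delta')=H\Delta'/\Delta$. So Theorem \ref{thm:sum} gives
\[
P_\cG(\phi)\ll\mu(\cG)^{1/2}H^{1+O(\eps)}.
\]
The first bound follows from \eqref{eq:mass}. For the second, rescale $\cG$ as in Lemma \ref{lem:scale} and note that $\mu(\cG)\ll M(\cG)^{1+\eps}$, again by \eqref{eq:mass}.
\end{proof}

\begin{cor}\label{cor:det}
If $\cG$ is a genus of integral matrices of determinant $D$, then $P_\cG(\phi)\ll D^{\frac{n-1}4+1+\eps}$. The same bound holds for the sum of $\phi(x)/\epsilon(x)$ over all positive definite integral classes of determinant $D$.
\end{cor}

\begin{proof}
Here $\Delta=1$ and $M(\cG)\ll D^{\frac{n-1}2+\eps}$, and there are $O(D^\eps)$ such genera.
\end{proof}

The next result limits any improvement of the exponent.

\begin{prop}\label{prop:opt}
Let $\phi$ be a Hecke--Maass cusp form with $P_{\cG_0}(\phi)\neq0$ for some genus $\cG_0$. Suppose that $P_\cG(\phi)\ll M(\cG)^{1/2+\eta}$ for all $\cG$, where $\eta>-\frac12$. At every odd prime $p$ where $\cG_0$ is unimodular, the Satake parameters $s_1,\dots,s_n$ of $\phi$ then satisfy $|s_i|\leq p^{(n-1)\eta}$. In particular $\eta\geq0$.
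\end{prop}

\begin{proof}
In this proof constants may depend on $p$ and $\cG_0$. Let $T_j$ be the Hecke operator which averages over sublattices with cyclic quotient of order $p^j$. Counting pairs of a lattice and a sublattice in two ways gives
\[
\frac{P_{\cG_0}(T_j\phi)}{M(\cG_0)}=\sum_\cG\pi_j(\cG)\frac{P_\cG(\phi)}{M(\cG)},
\]
where $\pi_j(\cG)$ is the proportion of these sublattices that lie in $\cG$.

At $p$, such a sublattice is $\{v:\langle v,w\rangle\equiv0\bmod p^j\}$ for a primitive vector $w$. Its type is $(2j-t,t)$ with $t=\min(j,\val\langle w,w\rangle)$, so its genus has mass $\asymp p^{(n-1)j-t}$. A given $t$ occurs with probability $\ll p^{-t}$. Hence the eigenvalue of $T_j$ is
\[
\ll\sum_{t\geq0}p^{-t}\big(p^{(n-1)j-t}\big)^{\eta-1/2}\ll p^{(n-1)j(\eta-1/2)}.
\]
By \cite[III (2.10) and V (3.3)]{Ma}, the absolute value of this eigenvalue is $\asymp p^{-(n-1)j/2}|q_j|$, where
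\[
\sum_{j\ge0}q_jX^j=\prod_{i=1}^n\frac{1-s_iX/p}{1-s_iX}.
\]
A pole nearest the origin is not cancelled, so $\limsup|q_j|^{1/j}=\max|s_i|$. This proves the first assertion. The second follows from $\prod s_i=1$.
\end{proof}

\section{Sublattices and Eisenstein series}
\label{sec:sub}

Let $N=n_1+n_2$ with $n_1,n_2\geq3$, and let $\phi_i$ be a Maass cusp form for $\GL_{n_i}(\Z)$. Define
\[
r(D)=\sum_\Lambda\frac1{\epsilon(\Lambda)}\sum_{L\subset\Lambda}\phi_1(L)\phi_2(L^\perp).
\]
Here $\Lambda$ runs over the classes in the genus of $\Z^N$, and $L$ runs over the primitive sublattices of rank $n_1$ and determinant $D$. As in \cite[Section 4]{CP}, the series $\sum r(D)D^{-s}$ is the orthogonal period of an Eisenstein series, now for the $(n_1,n_2)$ parabolic of $\GL_N$ and with cuspidal data. That Eisenstein series converges for $\re s>N/2$, and its unitary axis is $\re s=N/4$. The period turns out to converge up to a bounded distance from this axis.

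\begin{thm}\label{thm:sub}
We have $r(D)\ll D^{N/4+3/2+\eps}$. Consequently $\sum r(D)D^{-s}$ converges absolutely for $\re s>N/4+5/2$.
\end{thm}

\begin{proof}
A unimodular lattice with a primitive sublattice is the same as a pair of lattices $L_1,L_2$ with an anti-isometry between their discriminant bilinear forms \cite{Ni}. Therefore
\[
r(D)=\sum_{\cG_1,\cG_2}c(\cG_1,\cG_2)P_{\cG_1}(\phi_1)P_{\cG_2}(\phi_2).
\]
The sum is over the $O(D^\eps)$ pairs of integral genera of determinant $D$ and ranks $n_1,n_2$, and $c(\cG_1,\cG_2)$ counts the anti-isometries that produce an odd lattice. If it is nonzero, the two genera have the same type $\beta_p$ at each $p$, and $c(\cG_1,\cG_2)\leq\prod_p|O(A_p)|$. Here $A_p$ is the $p$-part of the discriminant form of $\cG_1$.

We claim that $|O(A)|\ll p^{\nu(\beta)}$ for $A=A_p$ and $\beta=\beta_p$. For odd $p$ choose an orthogonal basis whose first vector $e_1$ has order $p^{\beta_1}$. The group $(\Z/p^{\beta_1})^\times$ acts freely on the elements of this order, and each orbit contains at most two elements with the norm of $e_1$. So $e_1$ has at most $3p^{|\beta|-\beta_1}$ possible images, and the claim follows by induction.

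For $p=2$, there are $2^{|\beta|+\nu(\beta)}$ self-adjoint endomorphisms $\sigma$ of $A$, and each $1+8\sigma$ has a self-adjoint square root. So the orbit of the form under the automorphisms of the group $A$ has $\gg2^{|\beta|+\nu(\beta)}$ elements. There are at most $2^{|\beta|+2\nu(\beta)}$ such automorphisms, and the claim follows.

By \eqref{eq:mu} and \eqref{eq:mass}, $M(\cG_i)\ll D^{(n_i-1)/2+\eps}\prod p^{-\nu(\beta_p)}$. Hence
\[
c(\cG_1,\cG_2)M(\cG_1)^{1/2}M(\cG_2)^{1/2}\ll D^{(N-2)/4+\eps},
\]
and the first bound of Theorem \ref{thm:main} finishes the proof.
\end{proof}

\section{Further questions}
\label{sec:further}

We have determined the growth exponent of the orthogonal periods of a cusp form to within $4/n$. Several problems remain.

\begin{itemize}
\item One expects $P_\cG(\phi)\ll M(\cG)^{1/2+\eps}$. By Proposition \ref{prop:opt} this contains cases of the Ramanujan conjecture. A more accessible goal is the same bound in mean square over the integral genera of determinant at most $X$. In the light of Jacquet's conjecture, this should be a Rankin--Selberg estimate on the double cover of $\GL_n$.
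\item Our bounds are trivial in small rank. It would be interesting to reduce the losses at the two ends of the recursion far enough to reach ternary and quaternary forms.
\item We have not treated the continuous spectrum. Integral forms of determinant $D$ avoid a neighborhood of the cusp of measure $\asymp D^{-1/2}$, so square-root cancellation cannot hold uniformly over general test functions. What is the exact rate of equidistribution for an arbitrary genus?
\item For indefinite forms, flags with a vanishing minor also enter the unfolding of Section \ref{sec:cusp}. Bounding their contribution is the main step missing for an extension of Theorem \ref{thm:main} to all signatures.
\item Theorem \ref{thm:sub} averages over the genus of $\Z^N$. One would like a comparable bound for $\Z^N$ itself, with a weight on the Grassmannian, as in the equidistribution problems of \cite{AEW,AMW}.
\end{itemize}

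\end{document}
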